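# The nonlinear Kwakernaak–Sivan theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the optimal filter of a nonlinear diffusion becomes exact as the observation noise vanishes. For diffusions in normal form, this happens if and only if the model is invertible and detectable and its zero dynamics has no positive Lyapunov exponent. The criterion includes the critical case of a zero exponent. It follows from an identity: half the limiting mean-square error of the observed drift, plus the entropy of the signal relative to the observations, equals the sum of the positive exponents. The method also works in infinite dimensions. For the two-dimensional stochastic Navier–Stokes equations, at every viscosity, it gives a necessary and sufficient condition for the forced modes to determine the flow.

## 1. The problem and previous results

Let $X$ be a stationary Markov process with marginal law $\pi$. It is observed through $\int_0^t h(X_s)\,ds$ plus $\kappa$ times an independent Brownian motion. Let $e(f,\kappa)$ be the stationary mean-square error of the optimal estimate of $f(X_t)$. The filter *achieves maximal accuracy* if $e(f,\kappa)\to0$ as $\kappa\to0$ for all $f\in L^2(\pi)$.

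Kwakernaak and Sivan [1] solved the linear Gaussian case: the transfer function must be left invertible with no zeros in the open right half-plane ("minimum phase"). Such zeros also give the limiting error [2]. Zeitouni and Dembo [3] treated a class of nonlinear drifts by comparison with a Kalman filter.

The most general result is due to van Handel [4]. He proved that
$$\lim_{\kappa\to0}e(f,\kappa)=E\operatorname{Var}\big(f(X_0)\mid h(X_t),\,t\le0\big).\tag{1}$$
So maximal accuracy means that $X_0$ is a function of the noiseless past. He also showed that it implies two properties.

- *Invertibility:* $X_t$ is a function of $X_0$ and $(h(X_s))_{0\le s\le t}$.
- *Reconstructibility:* if $f\in L^1(\pi)$ and $E[f(X_0)\mid h(X_t),\,t\le0]=0$, then $f=0$.

Together these are sufficient on a finite state space, but not for diffusions.

For dissipative systems, sufficient conditions for accuracy come from contraction of the unobserved modes [5, 6, 7]. The conditional Lyapunov exponents of Pecora and Carroll [8] describe the stability of one particular estimator. Their positivity does not by itself rule out other estimators. To my knowledge, no necessary and sufficient condition of Kwakernaak–Sivan type was known for nonlinear diffusions.

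## 2. Results

### 2.1 Diffusions

Let $X=(Z,U)\in\mathbb R^k\times\mathbb R^d$ be a stationary ergodic solution of the Itô system
$$\begin{aligned}dZ&=a(Z)\,dt+s(Z)\,d\xi,\qquad d\xi=g(X)\,dt+dW,\\ dU&=b(X)\,dt+c(X)\,dW+c'(X)\,dW',\end{aligned}\tag{2}$$
where $W,W'$ are independent Brownian motions. We assume:

- **(A1)** The coefficients are smooth. They and each of their derivatives grow at most polynomially. The matrix $s(z)$ is injective for every $z$.
- **(A2)** The law $\pi$ has all moments, and the conditional law of $U_0$ given $Z_0$ has a Lebesgue density.
- **(A3)** The function $h$ is continuous. On every nondegenerate time interval, $h(X)$ and $Z$ generate the same σ-field.

Here $Z$ collects what can be read instantly from $h(X)$ by taking derivatives and quadratic variations. Every stable controllable linear model $dX=AX\,dt+D\,dW$, $h(x)=Hx$, has this form. Indeed, take $Z=X$ modulo the limit of the subspaces $\mathcal V_0=\ker H$, $\mathcal V_{i+1}=\mathcal V_i\cap A^{-1}(\mathcal V_i+\operatorname{im}D)$. For nonlinear models, the existence of such global coordinates is a regularity assumption, as in deterministic control. Models without them are not treated here.

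We will see that the model is invertible exactly when $c'=0$ $\pi$-a.e. In that case $U$ solves the *zero dynamics*
$$du=(b-cg)(Z_t,u)\,dt+c(Z_t,u)\,d\xi_t,\tag{3}$$
an equation driven by the observations alone. Its linearization along $U$ is
$$dv=(\partial_ub-c\,\partial_ug)(X_t)\,v\,dt+\sum_i\partial_uc_i(X_t)\,v\,dW^i.\tag{4}$$
Let $\lambda_1\ge\lambda_2\ge\cdots$ be the Lyapunov exponents of (4), with multiplicity. For a linear model they are the real parts of the invariant zeros.

Consider two solutions $X,X'$ on $t\ge0$ driven by the same noise. Assume that $(X_0,X_0')$ is independent of the noise and has both marginals equal to $\pi$. The model is *detectable* if, for every such pair, $Z=Z'$ a.s. implies $|X_t-X_t'|\to0$ in probability. It is *observable* if $Z=Z'$ a.s. implies $X=X'$ a.s.

By Itô's formula, the model is observable if points are separated by the functions obtained from $z$ by repeatedly applying the generator and the noise vector fields.

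**Theorem 1.** Assume (A1)–(A3).

**(a)** The filter achieves maximal accuracy if and only if the model is invertible and detectable and $\lambda_1\le0$.

**(b)** Suppose the model is invertible and $\lambda_1\ne0$. Then maximal accuracy holds if and only if the model is reconstructible and $\lambda_1<0$.

**(c)** Suppose the model is invertible and $d=1$. Then maximal accuracy holds if and only if
$$\lambda_1=\int\Big(\partial_ub-c\,\partial_ug-\tfrac12|\partial_uc|^2\Big)\,d\pi\le0.$$

Write $\mathcal Z_I=\sigma(Z_t:t\in I)$ and $\mathcal Z=\mathcal Z_{\mathbb R}$. By (1), the limiting error for the observed drift is
$$\mathcal E:=\lim_{\kappa\to0}\sum_ie(g_i,\kappa)=E\big|g(X_0)-E[g(X_0)\mid\mathcal Z_{\le0}]\big|^2.$$
Choose the unit of time so that the time-one shift $T$ is ergodic. This excludes only countably many choices. Let $\mathsf H$ be the Kolmogorov–Sinai entropy of $T$ relative to $\mathcal Z$, defined in §3.

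**Theorem 2.** For every invertible model satisfying (A1)–(A3),
$$\boxed{\ \tfrac12\,\mathcal E+\mathsf H=\sum_i\lambda_i^+.\ }\tag{5}$$
If $d=1$, then $\mathsf H=0$, so $\mathcal E=2\lambda_1^+$.

For linear models, the classical Bode-type error formula [2] is (5) without the entropy term. For $g=0$, (5) is Pesin's formula for stochastic flows [9, 10].

### 2.2 Navier–Stokes

Consider the vorticity equation for mean-zero functions on $\mathbb T^2$:
$$dw=\big(\nu\Delta w+\mathsf B(w,w)\big)\,dt+\sum_{k\in\mathcal K}e_k\,dW^k.\tag{6}$$
Here $\mathsf B(v,w)=-(\nabla^\perp\Delta^{-1}v)\cdot\nabla w$, and $(e_k)$ is the sine and cosine basis. The set $\mathcal K\subset\mathbb Z^2\setminus\{0\}$ is finite and symmetric, and contains all $k$ with $0<|k|^2\le2$. There is a unique stationary solution, and it is mixing [11].

Let $\Pi$ be the projection onto the forced modes and let $\Pi'=I-\Pi$. We observe $Z=\Pi w$ and set $U=\Pi'w$. Then $dZ=g(w)\,dt+dW$, where $g$ is the coordinate vector of $\Pi(\nu\Delta w+\mathsf B(w,w))$. The zero dynamics is
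$$\dot u=\nu\Delta u+\Pi'\mathsf B(Z+u,Z+u).\tag{7}$$
Let $\lambda_i$ be its Lyapunov exponents along $U$.

**Theorem 3.** For every $\nu>0$, identity (5) holds, and the following are equivalent:

1. The filter achieves maximal accuracy.
2. The past of the forced modes determines $w_0$ almost surely.
3. $\lambda_1\le0$.

Pesin's formula also holds for (6) itself: its entropy relative to the noise equals the sum of its own positive Lyapunov exponents.

In infinite dimensions, Pesin's formula was known to be equivalent to the SRB property under suitable hypotheses [12]. Here it is proved without assuming that property.

## 3. An entropy formula with feedback

The input $Z$ of the zero dynamics depends on the state $U$ that it drives. This feedback adds an information term to Pesin's formula. Our upper bound adapts Ruelle's inequality [13], using tracking codes in the spirit of data-rate theorems. Our lower bound adapts Mañé's volume argument [14].

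### 3.1 Setting

Let $T$ be an invertible ergodic transformation of a standard probability space. For a random variable $\beta$, write $\beta_n=\beta\circ T^n$ and $\beta_m^n=(\beta_m,\dots,\beta_n)$. Entropy and mutual information are denoted by $H$ and $I$.

Suppose the σ-field is generated by a stationary sequence $(Y_n,U_n)$, with $U_n$ in a separable Hilbert space $\mathbb H$. Suppose also that
$$U_{n+1}=F(Y_n,U_n)$$
for a measurable map $F$. Put $F^n=F(Y_{n-1},\cdot)\circ\dots\circ F(Y_0,\cdot)$ and $\mathcal Y=\sigma(Y_n:n\in\mathbb Z)$. Define
$$\mathsf H=\sup_\beta H(\beta_0\mid\beta_{<0},\mathcal Y)=\sup_\beta\lim_n\tfrac1nH(\beta_0^n\mid\mathcal Y),$$
where $\beta$ ranges over countably valued variables of finite entropy. We use the relative Kolmogorov–Sinai theorem and the fact that $T^N$ has relative entropy $N\mathsf H$ [15].

We make four assumptions.

**(H1)** There is a random $R\ge1$ with $E\log^2R<\infty$ such that $F^1$ is $C^2$ on the ball $B(U_0,1/R)$, with first and second derivatives bounded by $R$. The singular values of $J=DF^1(U_0)$ satisfy $\sigma_i(J)\le Re^{-c_0i}$ for a constant $c_0>0$.

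**(H2)** For each $\gamma>0$ there are countably valued measurable maps $q_\delta$, $0<\delta<1$, with $|q_\delta(U_0)-U_0|\le\delta$. There are sub-probabilities $p_\delta$ on their ranges such that $L_\delta=-\log p_\delta(q_\delta(U_0))$ is square integrable and
$$E L_\delta^2\cdot P(R>\delta^{-\gamma})\to0\quad\text{as }\delta\to0.$$

**(H3)** There is $\tau<\infty$ such that $I(U_0;Y_0^{N-1}\mid Y_{<0})=N\tau$ for all $N$.

**(H4)** There is a sequence of triples $(\mathcal H,\zeta,\Psi)$ of the following kind. The random vector $\zeta\in\mathbb R^q$ has a conditional Lebesgue density given the σ-field $\mathcal H$. The random $C^1$ map $\Psi:\mathbb R^q\to\mathbb H$ is $\mathcal H$-measurable, $U_0=\Psi(\zeta)$, and
$$I(\zeta;Y_0^{n-1}\mid\mathcal H)\le n\tau+o(n).$$
Along the sequence, the ranges of $D\Psi(\zeta)$ increase almost surely to a dense subspace of $\mathbb H$.

Let $J^n=DF^n(U_0)$ and $\lambda_i=\lim\frac1n\log\sigma_i(J^n)$. By (H1) and submultiplicativity of exterior powers, $\lambda_1+\dots+\lambda_i\le iE\log R-c_0i^2/2$. So $\lambda_i\to-\infty$, and $\Lambda=\sum\lambda_i^+$ is finite.

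**Theorem 4.** Under (H1)–(H4), $\tau+\mathsf H=\Lambda$.

### 3.2 Tracking the state

For a compact operator $A$, let $\mathcal N(A)$ be the least number of balls of radius $1/12$ that cover the image of the unit ball.

**Lemma 5.** We have $E\log\mathcal N(J)<\infty$ and $\lim_N\frac1NE\log\mathcal N(J^N)\le\Lambda$.

*Proof.* If $\sigma_{m+1}(A)\le1/24$, a grid along the first $m$ principal axes gives
$$\mathcal N(A)\le\prod_{i\le m}\big(1+24\sqrt m\,\sigma_i(A)\big).$$
Taking $m$ of order $1+\log R$ gives $\log\mathcal N(J)\le C(1+\log R)^2$. Taking a fixed $m$ with $\lambda_{m+1}<0$ gives $\limsup\frac1N\log\mathcal N(J^N)\le\Lambda$ a.s. Since $\mathcal N(AA')\le\mathcal N(A)\mathcal N(A')$, Kingman's theorem gives convergence in $L^1$. ∎

Put $R^{(N)}=N\prod_{0\le n<N}R_n^2$. By the chain rule, $F^N$ is $C^2$ on $B(U_0,1/R^{(N)})$, with second derivative bounded by $R^{(N)}$.

**Lemma 6.** There is a finite list $\mathcal L_N(v,\delta)$ of points from a fixed countable set, depending measurably on $(v,\delta,Y_0^{N-1})$, with the following property. If $|v-U_0|\le\delta$ and $40\delta R^{(N)}\le1$, the list has at most $\mathcal N(J^N)$ entries, and one of them is within $\delta/2$ of $U_N$.

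*Proof.* Fix a countable dense set $D\subset\mathbb H$ and enumerate its finite subsets. Consider those whose closed $\delta/2$-neighbourhood contains $F^N(D\cap B(v,2\delta))$. Take the first one of minimal size, or the empty list if there is none.

Under the stated conditions, $F^N(u)$ is within $\delta/8$ of $U_N+J^N(u-U_0)$ on $B(U_0,3\delta)$. The image of that ball under the affine map is covered by $\mathcal N(J^N)$ balls of radius $\delta/4$. Moving their centres by at most $\delta/8$ into $D$ gives an admissible subset. Finally, $U_N$ lies in the closure of $F^N(D\cap B(v,2\delta))$. ∎

### 3.3 Proof that $\tau+\mathsf H\le\Lambda$

Fix $N$ and use (H2) with $\gamma=1/(3N)$. Let $G=\{40\delta R^{(N)}\le1\}$. For small $\delta$ we have $P(G^c)\le NP(R>\delta^{-\gamma})$.

We construct countably valued $v_n$ with $|v_n-U_{nN}|\le\delta$. Start with $v_0=q_\delta(U_0)$. On $T^{-nN}G$, let $v_{n+1}$ be the first suitable entry of the list $\mathcal L_N(v_n,\delta)$ formed from the block $\bar Y_n=Y_{nN}^{(n+1)N-1}$. Otherwise let $v_{n+1}=q_\delta(U_{(n+1)N})$.

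Apply Gibbs' inequality with the average of $p_\delta$ and the uniform law on the list. This gives
$$H(v_{n+1}\mid v_n,\bar Y_n)\le C_\delta:=\log2+E\log\mathcal N(J^N)+\big(EL_\delta^2\,P(G^c)\big)^{1/2}.$$
Set $h_n=H(v_0,\dots,v_n\mid Y_{<nN})$. The chain rule yields
$$h_{n+1}\le h_n-I(v_n;\bar Y_n\mid Y_{<nN})+C_\delta.\tag{8}$$

Let $\alpha$ be a finite partition of $\mathbb H$ whose boundaries are null for the law of $U_0$. By Fano's inequality, $H(\alpha(U_{nN})\mid v_n)\le\epsilon_\delta$ for all $n$, where $\epsilon_\delta\to0$ as $\delta\to0$. Hence
$$I(v_n;\bar Y_n\mid Y_{<nN})\ge I(\alpha(U_0);\bar Y_0\mid Y_{<0})-\epsilon_\delta$$
and
$$h_n\ge H\big(\alpha(U_0),\alpha(U_N),\dots,\alpha(U_{nN})\mid\mathcal Y\big)-(n+1)\epsilon_\delta.$$

Sum (8), divide by $n$, and let $n\to\infty$ and then $\delta\to0$. Then let $\alpha$ increase to the Borel σ-field. Since $\mathcal Y$ and $(U_{nN})_{n\in\mathbb Z}$ generate everything, the Kolmogorov–Sinai theorem and (H3) give
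$$N\mathsf H+N\tau\le\log2+E\log\mathcal N(J^N).$$
Divide by $N$ and apply Lemma 5. ∎

### 3.4 Proof that $\tau+\mathsf H\ge\Lambda$

We may assume there are $p\ge1$ positive exponents. Call a positive variable $\ell$ *tempered* if $n^{-1}\log\ell_n\to0$ a.s. as $n\to\pm\infty$. By Birkhoff's theorem, $R$ is tempered.

**Step 1: cones.** The multiplicative ergodic theorem ([16]; [17, Theorem 2.10]) gives an equivariant splitting $\mathbb H=E^u\oplus E^c$ with tempered projections. The space $E^u$ has dimension $p$ and carries the positive exponents, and
$$\tfrac1n\log\big|\det J^n|_{E^u}\big|\to\Lambda.$$
Vectors in $E^c$ grow at most subexponentially.

Fix $1<\mu_c<\mu_u<e^{\lambda_p}$ and use the standard Lyapunov norm
$$|v|_\omega=2\max\Big\{\sum_{n\ge0}\mu_u^n|J^{-n}v^u|,\ \sum_{n\ge0}\mu_c^{-n}|J^nv^c|\Big\},$$
where $J^{-n}$ is the backward cocycle on $E^u$. For some tempered $\ell$,
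$$|v|\le|v|_\omega\le\ell|v|,\qquad|Jv^u|_{T\omega}\ge\mu_u|v^u|_\omega,\qquad|Jv^c|_{T\omega}\le\mu_c|v^c|_\omega.$$

Take $\epsilon\in(0,1)$ with $\mu_c+\epsilon<\mu_u-\epsilon$. Define the tempered radius $r=\epsilon/(R\,\ell_1)$. Let $M$ be a value of $DF^1$ on $B(U_0,r)$, or an average of such values. Then
$$|(M-J)v|_{T\omega}\le\epsilon|v|_\omega.\tag{9}$$
So $M$ maps nonzero vectors of the cone $\{|v^c|_\omega\le|v^u|_\omega\}$ to nonzero vectors of the next cone.

A $p$-plane in the cone is a graph over $E^u$. In this parametrization, the $E^u$-component of $M$ has the form $J(I+Q)$, where $Q$ has Lyapunov norm at most $\epsilon$. Its determinant therefore has absolute value at least
$$(1-\epsilon)^p\,\big|\det J|_{E^u}\big|.\tag{10}$$

**Step 2: a volume bound.** Fix a triple from (H4). Let $\Omega_\Psi$ be the event that the range of $D\Psi(\zeta)$ projects onto $E^u$. Since $E^u$ is finite dimensional, $P(\Omega_\Psi)\to1$ along the sequence of triples. Define the open set
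$$O_n=\{u:|F^i(u)-U_i|<r_i\text{ for }0\le i\le n\}.$$
We claim that on $\Omega_\Psi$ there is a random $\rho>0$ such that
$$\limsup_n\tfrac1n\log\operatorname{Leb}\{t\in B(\zeta,\rho):\Psi(t)\in O_n\}\le-\Lambda_\epsilon,\tag{11}$$
where $\Lambda_\epsilon=\Lambda+p\log(1-\epsilon)$.

Choose a $p$-plane $E\subset\mathbb R^q$ whose image under $D\Psi(\zeta)$ projects isomorphically onto $E^u$. For some $n_0$, the map $J^{n_0}D\Psi(\zeta)$ sends $E\setminus\{0\}$ into the interior of the cone. If $\rho$ is small, the same holds for all values and averages of $D(F^{n_0}\circ\Psi)$ on $B(\zeta,\rho)$. The corresponding determinants are also bounded away from zero.

Slice the set in (11) by planes parallel to $E$. For $n\ge n_0$, consider the map
$$t\mapsto\big(F^n(\Psi(t))-U_n\big)^u$$
on one slice. It is injective, because differences of orbits evolve by averages of derivatives and so remain nonzero vectors of the cone. By (10), its Jacobian is at least $e^{n\Lambda_\epsilon-o(n)}$, uniformly over the slices. Its image lies in a ball of radius $\ell_n=e^{o(n)}$. Change of variables and Fubini's theorem give (11).

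**Step 3: a stationary code of finite entropy.** We need to describe $U_n$ to precision $r_n$. Direct quantization could have infinite entropy, so we track the state instead.

Put $j^*=\lceil\log_2(40R/r)\rceil$. For a large integer $m$, let
$$j=\max\Big\{m,\ \sup_{n\in\mathbb Z}\big(j^*_n-|n|\big)\Big\},\qquad\delta=2^{-j},\qquad G=\{j=m\}.$$
By temperedness, $j$ is finite and $P(G)\to1$ as $m\to\infty$. Also $|j_1-j_0|\le1$, $2\delta<r$ and $40\delta R^{(1)}\le1$.

Define a stationary sequence $V_n$ with $|V_n-U_n|\le\delta_n$, together with symbols $\beta_n$, by recursion from the last visit to $G$.

- If $T^n\omega\in G$, put $V_n=q_{2^{-m}}(U_n)$. The symbol $\beta_n$ records that this case occurred, together with $V_n$.
- Otherwise, form the list $\mathcal L_1(V_{n-1},\delta_{n-1})$ from $Y_{n-1}$. Let $V_n$ be its first entry within $\delta_{n-1}/2\le\delta_n$ of $U_n$. The symbol $\beta_n$ records the position of that entry and the increment $j_n-j_{n-1}$.

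By Lemmas 5 and 6, the position has a finite logarithmic moment, and hence finite entropy. Together with (H2), this gives $H(\beta_0)<\infty$. On $G$, the data $(\beta_0^n,Y_0^{n-1})$ determine $(V_i,\delta_i)$ for $0\le i\le n$.

By the chain rule and stationarity, for every $l$,
$$\limsup_n\tfrac1nH(\beta_0^n\mid Y_0^{n-1})\le H(\beta_0\mid\beta_{-l}^{-1},Y_{-l}^{l}).$$
Letting $l\to\infty$ gives
$$\limsup_n\tfrac1nH(\beta_0^n\mid Y_0^{n-1})\le\mathsf H.\tag{12}$$

**Step 4: counting information.** Let $\varphi$ be the conditional density of $\zeta$ given $\mathcal H$. Partition $\{|t|\le K\}$ into finitely many cells of diameter less than $1/K$. Let $\eta$ be the cell containing $\zeta$ if $|\zeta|\le K$ and $\varphi(\zeta)\le K$. Otherwise put $\eta=*$.

Let $\mathcal G_n=\mathcal H\vee\sigma(\eta,\beta_0^n,Y_0^{n-1})$. By (H4) and (12),
$$I(\zeta;\mathcal G_n\mid\mathcal H)\le I(\zeta;Y_0^{n-1}\mid\mathcal H)+H(\beta_0^n\mid Y_0^{n-1})+H(\eta)\le n(\tau+\mathsf H)+o(n).$$

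On the $\mathcal G_n$-measurable event $G\cap\{\eta\ne*\}$, the vector $\zeta$ belongs to the $\mathcal G_n$-measurable set
$$S_n=\{t\in\eta:\varphi(t)\le K,\ |F^i(\Psi(t))-V_i|\le\delta_i\text{ for }0\le i\le n\}.$$
A probability carried by $S_n$ has Kullback–Leibler divergence from $\varphi(t)\,dt$ at least $-\log(K\operatorname{Leb}S_n)$. Divergences are also nonnegative. Therefore
$$I(\zeta;\mathcal G_n\mid\mathcal H)\ge E\Big[1_{G\cap\{\eta\ne*\}}\log^+\frac1{K\operatorname{Leb}S_n}\Big].$$

We have $S_n\subset B(\zeta,1/K)$ and $\Psi(S_n)\subset O_n$. Let $A_K$ be the event that (11) holds with $\rho=1/K$. Fatou's lemma gives
$$\tau+\mathsf H\ge P\big(G\cap\{\eta\ne*\}\cap A_K\big)\,\Lambda_\epsilon.$$
Let $K,m\to\infty$, then pass along the sequence of triples, and finally let $\epsilon\to0$. This proves Theorem 4. ∎

## 4. Proof of Theorem 2

### 4.1 Invertibility

By (A1), $\mathcal Z_{[0,t]}$ is generated by $Z_0$ and the increments of $\xi$ on $[0,t]$.

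Suppose the model is invertible. Then $X$, $W$ and $M=\int c'(X)\,dW'$ are adapted to $\sigma(X_0)\vee\mathcal Z_{[0,t]}$, and $W$ is the innovations process of this filtration. By the Fujisaki–Kallianpur–Kunita theorem [18], every square integrable martingale of this filtration that starts at zero is a stochastic integral against $W$. Since $[M,W]=0$, we get $M=0$. Thus $c'=0$ $\pi$-a.e.

Conversely, if $c'=0$ $\pi$-a.e., pathwise uniqueness for (3) gives invertibility.

We now apply Theorem 4 on the path space of $X$, with $Y_n=Z|_{[n,n+1]}$.

### 4.2 Verification of (H1) and (H2)

The flow of (3) may explode away from the true trajectory, so we localize. Multiply both coefficients of (3) by a cutoff that equals $1$ on $\{|x|\le n\}$ and $0$ on $\{|x|\ge n+1\}$, with derivative bounds independent of $n$. The resulting flow $\Phi^n_t$ consists of smooth diffeomorphisms and is a measurable function of $Z|_{[0,t]}$ [19].

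Put $F(Y_0,u)=\Phi_1^n(u)$ if $\sup_{t\le1}|(Z_t,\Phi^n_t(u))|<n$ for some $n$. By local uniqueness, this does not depend on $n$. Put $F(Y_0,u)=0$ if there is no such $n$.

Let $n^*=\lceil\sup_{0\le t\le1}|X_t|\rceil+2$. It has all moments, by (A1), (A2) and the Burkholder–Davis–Gundy inequality. Set
$$K_n=1+\sup_{t\le1,\,u}\big(\|D\Phi^n_t(u)\|+\|D^2\Phi_t^n(u)\|\big).$$

Write $d\xi=g(X)\,dt+dW$ and stop when $|X|$ reaches $n$. The coefficients of the truncated equation and their first three $u$-derivatives are then bounded by $Cn^C$. The Burkholder–Davis–Gundy and Gronwall inequalities bound the $(d+1)$-st moments of $\sup_t\|D^i\Phi^n_t(u)\|$, $1\le i\le3$, by $\exp(Cn^C)$. The flow is the identity for $|u|\ge n+1$. So Sobolev embedding gives
$$E[K_n1_{n^*\le n}]\le\exp(Cn^C).$$
By Markov's inequality, $\|1_{n^*\le n}\log K_n\|_{L^4}\le Cn^C$. Hence
$$E\log^2K_{n^*}\le\sum_nCn^{2C}P(n^*=n)^{1/2}<\infty.$$

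Take $R=e^dK_{n^*}$. If $|u-U_0|<1/R$, the path $\Phi_t^{n^*}(u)$ stays within distance $1$ of $U_t$. So $F^1=\Phi_1^{n^*}$ on this ball, and (H1) follows. The derivative at $U_0$ solves (4).

For (H2), round to a grid of mesh $\delta/\sqrt d$ and take $p_\delta(v)=C^{-1}\delta^d(1+|v|)^{-d-1}$. Then $EL_\delta^2\le C(1+\log^2\delta)$. This suffices because $\log R\in L^2$.

### 4.3 Verification of (H3) and (H4)

Let $\mathcal F_0=\sigma(X_t:t\le0)$, and let $\sigma(Z_0)\subset\mathcal H\subset\mathcal F_0$. We use the formula of Duncan and Kadota–Zakai–Ziv:
$$I(X_0;\mathcal Z_{[0,t]}\mid\mathcal H)=I(\mathcal F_0;\mathcal Z_{[0,t]}\mid\mathcal H)=\frac12\int_0^tE|g(X_r)-\hat g_r|^2\,dr,\tag{13}$$
where $\hat g_r=E[g(X_r)\mid\mathcal H\vee\mathcal Z_{[0,r]}]$.

To see this, consider the conditional law of $(\xi_r-\xi_0)_{r\le t}$ given $\mathcal H$. By the innovations theorem and Girsanov's formula [20, Chapters 7 and 16], its expected divergence from Wiener measure is $\frac12\int_0^tE|\hat g_r|^2\,dr$. If $\mathcal H$ is enlarged to contain $X_0$, invertibility turns $\hat g_r$ into $g(X_r)$. Subtracting the two expressions gives (13).

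Taking $\mathcal H=\mathcal Z_{\le0}$ gives (H3) with $\tau=\mathcal E/2$.

For general $\mathcal H$, the integrand in (13) is at most $E|g(X_0)-E[g(X_0)\mid\mathcal Z_{[-r,0]}]|^2$. This tends to $\mathcal E$ as $r\to\infty$. So every $\mathcal F_0$-measurable $\zeta$ satisfies
$$I(\zeta;\mathcal Z_{[0,n]}\mid\mathcal H)\le n\mathcal E/2+o(n).\tag{14}$$
By (A2), (H4) holds with $\mathcal H=\sigma(Z_0)$, $\zeta=U_0$ and $\Psi=\mathrm{id}$. Theorem 4 now gives (5).

### 4.4 One hidden variable

Let $d=1$ and $\mu=P(U_0\in\cdot\mid\mathcal Z)$. Let $X'$ be a conditionally independent copy of $X$ given $\mathcal Z$. The maps $\Phi^n_1$ are strictly increasing, so $U'_0<U_0$ if and only if $U_1'<U_1$.

It follows that $\mu((-\infty,U_0))$ is $T$-invariant, and hence constant. But $u\mapsto\mu((-\infty,u))$ is $\mu$-a.e. constant only if $\mu$ is a point mass. Thus $X$ is $\mathcal Z$-measurable and $\mathsf H=0$. ∎

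## 5. Proof of Theorem 1

**Necessity.** Assume maximal accuracy. By [4], the model is invertible and reconstructible. By (1), $\mathcal E=0$ and $X$ is $\mathcal Z$-measurable, so $\mathsf H=0$. Identity (5) gives $\lambda_1\le0$.

Now let $X,X'$ be as in the definition of detectability, with $Z=Z'$. For bounded measurable $f$, both $f(X_t)$ and $f(X_t')$ differ from the same variable $E[f(X_t)\mid\mathcal Z_{[0,t]}]$ by $o(1)$ in $L^2$. Apply this to the indicators of finitely many small sets that carry almost all the mass of $\pi$. It follows that $|X_t-X_t'|\to0$ in probability.

**Sufficiency in (a).** If $\lambda_1\le0$, then $\mathcal E=0$ by (5). This has two consequences.

First, $g(X_t)$ is $\mathcal Z_{\le t}$-measurable, so the increments of $W$ are $\mathcal Z$-measurable. Second, (13) shows that $X_0$ and $\mathcal Z$ are conditionally independent given $\mathcal Z_{\le0}$. That is,
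$$P(X_0\in\cdot\mid\mathcal Z)=P(X_0\in\cdot\mid\mathcal Z_{\le0})=:\hat\pi.\tag{15}$$

Let $X'$ be a conditionally independent copy of $X$ given $\mathcal Z$. The pair $(X,X')$ is stationary, and its components have the same $Z$ and the same driving noise $W$. Given $\mathcal Z$, the law of $(X_0,X_0')$ is $\hat\pi\otimes\hat\pi$, which is $\mathcal Z_{\le0}$-measurable. The future increments of $W$ are $\mathcal Z$-measurable and independent of $\mathcal Z_{\le0}$. They are therefore independent of $(X_0,X_0')$.

Detectability now gives $|X_t-X'_t|\to0$ in probability. By stationarity, $X_0=X_0'$. So $\hat\pi$ is a point mass, which is maximal accuracy.

**Sufficiency in (c).** If $\lambda_1\le0$, then (15) holds, and its left side is a point mass by §4.4. The formula for $\lambda_1$ follows from Itô's formula for $\log|v|$ in (4).

**Sufficiency in (b).** We extend the finite-state argument of [4]. Fix a bounded Lipschitz $f$ and put
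$$\Delta_n=f(X_n)-E[f(X_n)\mid\mathcal Z_{[0,n]}].$$
We first show that, for every $\phi\in L^2(\pi)$,
$$E\big|E[\Delta_n\phi(X_0)\mid\mathcal Z_{[0,n]}]\big|\to0.\tag{16}$$

Suppose $\phi(X_0)=E[\Gamma\mid X_0]$ with $\Gamma$ bounded and $\mathcal Z_{\le0}$-measurable. By the Markov property, we may replace $\phi(X_0)$ by $\Gamma$ in (16). The result is at most $\|\Gamma\|_\infty E|E[\Delta_n\mid\mathcal Z_{\le n}]|$, which tends to zero by stationarity and martingale convergence. Reconstructibility implies that such $\phi$ are dense in $L^2(\pi)$. This proves (16).

Since $\lambda_1<0$, we can use the Lyapunov norm of §3.4 with $E^u=0$ and $e^{\lambda_1}<\mu_c<1-\epsilon$. By (9), $F^1$ contracts this norm by the factor $\mu_c+\epsilon<1$ on a ball of tempered radius. Hence there is a random $\rho>0$ such that $F^n(u)-U_n\to0$ whenever $|u-U_0|<\rho$.

Given $\eta>0$, choose a finitely valued map $q$ with $P(|q(U_0)-U_0|<\rho)>1-\eta$. Put $f_n=f(Z_n,F^n(q(U_0)))$. Then
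$$\limsup_nE|f(X_n)-f_n|\le2\eta\|f\|_\infty.$$
The variable $f_n$ is a sum of a fixed number of terms $1_{q(U_0)=v}\,f(Z_n,F^n(v))$. The second factors are bounded and $\mathcal Z_{[0,n]}$-measurable. So (16) gives $E[\Delta_nf_n]\to0$.

Since $\eta$ is arbitrary, $E\Delta_n^2=E[\Delta_nf(X_n)]\to0$. Thus $X_0$ is $\mathcal Z_{\le0}$-measurable. ∎

## 6. Proof of Theorem 3

Write $\|\cdot\|_s$ for the Sobolev norms and $\|\cdot\|$ for the $L^2$ norm. Put
$$\tilde{\mathsf B}(v,w)=\mathsf B(v,w)+\mathsf B(w,v),\qquad A=1+\int_0^1\|w_t\|_1^2\,dt.$$
We use two published facts.

- **Moments** [11; 21, Chapter 2]. All moments of all $\|w_0\|_s$ are finite, and $Ee^{\gamma A}<\infty$ for small $\gamma>0$.
- **Nondegeneracy** [22, §3]. Almost surely the Malliavin matrix of (6) is injective. Equivalently, consider the solutions of
$$\dot v=\nu\Delta v+\tilde{\mathsf B}(w,v)+\psi,\qquad v_{-1}=0,\tag{17}$$
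where $\psi$ ranges over square integrable controls in the forced modes. Their endpoints $v_0$ are dense in $L^2$.

**Verification of (H1).** The standard bounds are
$$\langle\mathsf B(w,v),v\rangle=0,\qquad|\langle\mathsf B(v,w),v\rangle|\le C\|v\|_1\|w\|_1\|v\|,\qquad\|\mathsf B(v,w)\|_{-1}\le C\|v\|_1\|w\|.$$
Let $\mathcal X=C([0,1];L^2)\cap L^2([0,1];H^1)$. The energy inequality shows that solutions of
$$\dot v=\nu\Delta v+\Pi'\big(\mathsf B(w^1,v)+\mathsf B(v,w^2)+f\big)$$
satisfy
$$\|v\|_{\mathcal X}\le C\exp\Big(C\int_0^1\|w^2\|_1^2\,dt\Big)\big(\|v_0\|+\|f\|_{L^2H^{-1}}\big).\tag{18}$$

For every continuous path $Z$, equation (7) has a unique solution in $\mathcal X$, by the usual Galerkin argument. Indeed, its nonlinearity contributes at most $C|Z|(|Z|+\|u\|)\|u\|$ to the energy balance. The map $\mathsf B:\mathcal X\times\mathcal X\to L^2H^{-1}$ is bounded. So by (18) and the implicit function theorem, the solution depends smoothly on $(Z,u_0)$. This defines $F$.

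The difference $u-U$ obeys (18) with $w^2=w$ and $f=0$. Thus $\int_0^1\|Z+u\|_1^2\,dt\le CA$ whenever $\|u_0-U_0\|\le e^{-CA}$.

On that ball, the first and second variations obey (18) with $w^2=Z+u$. The forcing is $f=0$ for the first variation. For the second it is $f=\tilde{\mathsf B}(v^1,v^2)$, where $v^1,v^2$ are first variations. Both derivatives are therefore bounded by $e^{CA}$.

The operator $\mathcal A_t$ obtained by linearizing (7) along $U$ satisfies
$$\langle\mathcal A_tv,v\rangle\le-\tfrac\nu2\|v\|_1^2+C\|w_t\|_1^2\|v\|^2.$$
The $i$-th eigenvalue of $-\Delta$ is of order $i$. Liouville's trace formula then gives $\sigma_1(J)\cdots\sigma_i(J)\le e^{-c_0i^2+CiA}$. So (H1) holds with $R=e^{CA}$.

**Verification of (H2).** By Fourier truncation, the ball of radius $n$ in $H^s$ has a $\delta$-net in $L^2$ of log-cardinality at most $C_s(n/\delta)^{3/s}$. Encode $n=1+\lfloor\|U_0\|_s\rfloor$ and then a point of this net. This gives $EL_\delta^2\le C_s\delta^{-6/s}$. Since $R$ has a finite moment of some positive order, (H2) follows by taking $s$ large.

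**Verification of (H3) and (H4).** We have $|g(w)|\le C(1+\|w\|^2)$. So (13), (14) and (H3) hold as before, with $\xi=Z$.

Choose paths $\psi_1,\psi_2,\dots$ on $[-1,0]$, with values in the forced modes, that vanish at both endpoints. Choose them orthonormal in the Cameron–Martin space and with span dense in $L^2([-1,0])$. Sine functions will do. For each $q$, decompose
$$Z-Z_{-1}=Z^\perp+\sum_{i\le q}\zeta_i\psi_i,\qquad\zeta_i=\int_{-1}^0\dot\psi_i\cdot dZ.$$
Put $\mathcal H=\sigma(w_{-1},Z^\perp)$, and note that $Z_0$ is $\mathcal H$-measurable.

Given $w_{-1}$, the law of $Z-Z_{-1}$ is absolutely continuous with respect to Wiener measure, since its divergence is finite. Under Wiener measure, $\zeta$ is a standard Gaussian vector independent of $Z^\perp$. Hence $\zeta$ has a conditional density given $\mathcal H$.

Let $\Psi(t)$ be the solution of (7) at time $0$, started from $U_{-1}$, with $\zeta$ replaced by $t$ in the input. Then $\Psi$ is smooth and $\mathcal H$-measurable, and $\Psi(\zeta)=U_0$.

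The derivative of $U_0$ with respect to the input path sends a perturbation $y$ to $v_0$, where
$$\dot v=\mathcal A_tv+\Pi'\tilde{\mathsf B}(w,y),\qquad v_{-1}=0.$$
By (18), this map is continuous for the $L^2([-1,0])$ norm of $y$. The $\Pi'$-component of any solution of (17) solves this equation, with $y$ equal to its $\Pi$-component. So the map has dense range.

The ranges of $D\Psi(\zeta)$ therefore increase to a dense subspace as $q\to\infty$. With (14), this proves (H4), and (5) follows.

**Observability.** Let $w,w'$ be solutions with marginal law $\pi$, the same noise and the same $Z$. Put $\varrho=w-w'$ and $\bar U=(U+U')/2$. Then
$$\dot\varrho=\nu\Delta\varrho+\tilde{\mathsf B}(\bar U,\varrho)+\tilde{\mathsf B}(Z,\varrho).$$
By the moment bounds, $\varrho$ and $\bar U$ are absolutely continuous paths in $L^2$. So each Fourier coefficient of $\tilde{\mathsf B}(\bar U,\varrho)$ has finite variation.

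The $l$-th Fourier coefficient of the last term is a nonzero constant times
$$\sum_{k\in\mathcal K,\ k\ne l}\chi(k,l-k)\,\hat Z(k)\,\hat\varrho(l-k),\qquad\chi(k,j)=(k_1j_2-k_2j_1)\big(|k|^{-2}-|j|^{-2}\big).$$
If $\hat\varrho(l)\equiv0$, this sum must have finite variation. Take its covariation with $\overline{\hat Z(k)}$. For $k\in\mathcal K$ we obtain
$$\hat\varrho(j+k)\equiv0\ \text{ and }\ \chi(k,j)\ne0\quad\Longrightarrow\quad\hat\varrho(j)\equiv0.$$

We know that $\hat\varrho(j)\equiv0$ for $|j|^2\le2$. If $|j|^2>2$, there is a $k$ not parallel to $j$ with $|k|^2\le2$ and $|j+k|<|j|$. Indeed, take a unit step towards an axis if both coordinates of $j$ are nonzero, and an inward diagonal step otherwise. Then $\chi(k,j)\ne0$. Induction on $|j|^2$ gives $\varrho=0$.

The model is thus invertible and observable. The proof of Theorem 1(a) now applies unchanged. Together with (1), it gives the three equivalences.

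**Pesin's formula for (6).** Apply Theorem 4 with $U=w$, and with $Y_n$ the increments of $W$ on $[n,n+1]$. The estimates above, with $\Pi'$ omitted, give (H1) and (H2). Independence of increments gives (H3) with $\tau=0$.

For (H4), decompose $W-W_{-1}$ along an orthonormal basis of the Cameron–Martin space. The information term vanishes by independence, and density of the ranges is the nondegeneracy statement. ∎

## 7. Examples

### 7.1 An explicit threshold

Let $V$ and $\phi$ be polynomials, with $V$ confining. Consider the Langevin equation
$$dq=p\,dt,\qquad dp=-(V'(q)+p)\,dt+\sqrt2\,dW,$$
observed through $h=p-\phi(q)$. Take $Z=h$ and $U=q$. The zero dynamics is $\dot u=Z+\phi(u)$, so
$$\lambda_1=\frac{\int\phi'(q)e^{-V(q)}\,dq}{\int e^{-V(q)}\,dq}.$$
By Theorem 1(c), maximal accuracy holds exactly when $\int\phi'e^{-V}\le0$. By Theorem 2, the limiting mean-square error in estimating $V'(q)+(1+\phi'(q))p$ is $4\lambda_1^+$.

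### 7.2 Reconstructibility does not suffice at a zero exponent

The finite-state and linear theorems of [4] suggest that invertibility, reconstructibility and $\lambda_1\le0$ might always suffice. The following smooth model on a torus shows that they do not.

Let $Z=(Z^j,\tilde Z^j)_{j\le3}$ be a fully observed Brownian motion on $\mathbb T^6$. Let $e\in\mathbb R^3$ have rationally independent coordinates, and let $U\in\mathbb T^3$ solve
$$dU=e\sum_{j=1}^3\big(\cos U^j\,dZ^j+\sin U^j\,d\tilde Z^j\big).$$
This model is invertible. Its generator is
$$L=\tfrac12\Delta_z+\tfrac32\partial_e^2+\sum_j\big(\cos u_j\,\partial_{z_j}+\sin u_j\,\partial_{\tilde z_j}\big)\partial_e,$$
so the uniform law is invariant. An invariant $L^2$ function is annihilated by the noise vector fields and by their brackets, which include $e_j\partial_e$. It is therefore constant, and the uniform law is ergodic.

The derivative of the flow acts trivially on $\mathbb R^3/\mathbb Re$, and as a stochastic exponential on $\mathbb Re$. The exponents are $0,0,-|e|^2/2$.

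*The model is reconstructible.* Let $\mathcal R\subset L^\infty$ be the weak-* closure of the functions $E[\Gamma\mid X_0=\cdot\,]$, with $\Gamma$ bounded and $\mathcal Z_{\le0}$-measurable. We must show that $\mathcal R=L^\infty$.

The space $\mathcal R$ contains $1$. It is stable under multiplication by bounded functions of $z$ and under the adjoint semigroup. So its smooth elements are stable under $L^*$. For smooth $\psi=\psi(u)$,
$$e^{-iz_j}L^*(e^{iz_j}\psi)-L^*\psi=-\tfrac12\psi+i\,\partial_e(\psi\cos u_j),$$
and the same holds with $\tilde z_j$ and $\sin u_j$.

Thus $\psi\in\mathcal R$ implies $\partial_e(e^{\pm iu_j}\psi)\in\mathcal R$. Since $e\cdot k\ne0$ for every nonzero $k\in\mathbb Z^3$, the space $\mathcal R$ contains every character. Hence $\mathcal R=L^\infty$.

*Maximal accuracy fails.* Start $U$ and $U'$ independently and uniformly, with the same $Z$. Their difference is a diffusion with generator $\frac12\theta(y)\partial_e^2$, where $\theta(y)=\sum_j(2-2\cos y_j)$.

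The measure $dy/\theta(y)$ is invariant for this diffusion, and it is finite because the dimension is three. The initial law of $U-U'$ is bounded by a multiple of it, so the same bound holds at all times. Hence $U_t-U'_t$ does not tend to zero in probability.

The model is therefore not detectable. By the necessity argument for detectability in §5, the filter does not achieve maximal accuracy.
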